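\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\Co}{\mathcal{C}o\,}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tsr}{tsr}

\begin{document}

\begin{abstract}
We describe the kernels of the operators that carry the weighted coorbit spaces of one representation onto those of another. Each such kernel is concentrated along the graph of a quasi-isometry between the two groups. For modulation spaces we determine which quasi-isometries of $\R^{2d}$ occur. They are exactly those that preserve the symplectic area of closed curves up to an error proportional to the length. In particular, every bi-Lipschitz canonical transformation has a unitary quantization. As further consequences we find all $*$-automorphisms of the algebra of pseudodifferential operators with symbols in $S^0_{0,0}$, and we show that the outer automorphism group of Sj\"ostrand's algebra is the symplectic group.
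\end{abstract}

\title{Kernels of Isomorphisms in Coorbit Theory}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{42B35, 35S30, 47G30, 46L80}
\keywords{Kernel theorems, coorbit theory, modulation spaces, Fourier integral operators, quasi-isometries, $K$-theory}
\maketitle

\section{Introduction}

Isomorphisms between spaces of functions tend to come from transformations of the underlying space. By the theorem of Banach and Stone, for example, every surjective linear isometry of $C(X)$ is a weighted composition operator. In microlocal analysis the underlying space is a phase space. Here Duistermaat and Singer \cite{DS} proved, under a cohomological assumption, that an order-preserving isomorphism between algebras of classical pseudodifferential operators is conjugation by a Fourier integral operator. The transformation of phase space is read off from the principal symbols, and it is canonical because commutators correspond to Poisson brackets.

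Time-frequency analysis has no principal symbols. Instead one works with the kernel $k_A(z,\zeta)=\langle A\psi_z,\psi_\zeta\rangle$ of an operator with respect to the time-frequency shifts $\psi_z$, $z\in\R^{2d}$, of a Gaussian. The kernel theorems of Feichtinger \cite{F80} and of Cordero and Nicola \cite{CN} decide from the size of $k_A$ whether $A$ is bounded between certain modulation spaces. Balazs, Gr\"ochenig and Speckbacher \cite{BGS} proved such theorems for the coorbit spaces of any two integrable representations. In this paper we pass from bounded operators to isomorphisms.

A single modulation space $M^p_m(\R^d)$ is isomorphic to $\ell^p$ and retains no information about phase space. We therefore consider all weights at once. An invertible operator on $L^2(\R^d)$ will be called a \emph{symmetry} if it permutes the spaces $M^p_m$, where $p$ is fixed and $m$ runs through the polynomially moderate weights. Examples are the metaplectic operators and, more generally, the invertible Fourier integral operators whose kernel satisfies
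\begin{equation}\label{fio}
|k_A(z,\zeta)|\leq C_N(1+|\zeta-\chi(z)|)^{-N}\qquad\text{for all }N .
\end{equation}
Operators of this type were studied by Bony \cite{Bony}, Tataru \cite{Tataru}, and Cordero, Gr\"ochenig, Nicola and Rodino \cite{CGNR,CGNR2}. In these works $\chi$ is assumed to be a canonical transformation, and invertible operators are obtained from additional data such as a Hamiltonian flow. This raises two questions. Does every symmetry satisfy \eqref{fio} for some map $\chi$? And for which maps $\chi$ is there such an operator?

Let $[\cdot,\cdot]$ be the symplectic form on $\R^{2d}$. We call a quasi-isometry $\chi$ of $\R^{2d}$ \emph{coarsely symplectic} if there is a constant $C$ such that
\begin{equation}\label{cs}
\Big|\sum_{j=1}^{\ell}[\chi(z_{j-1}),\chi(z_j)]-\sum_{j=1}^{\ell}[z_{j-1},z_j]\Big|\leq C\ell
\end{equation}
for every closed chain $z_0,z_1,\dots,z_\ell=z_0$ with $|z_j-z_{j-1}|\leq1$. Each sum is twice the symplectic area of a polygon and can be of size $\ell^2$. Theorems~\ref{thm-rigid} and~\ref{thm-main} answer both questions:

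\smallskip
\emph{An invertible operator is a symmetry of the modulation spaces if and only if it satisfies \eqref{fio} for some quasi-isometry $\chi$. A given quasi-isometry occurs if and only if it is coarsely symplectic, and in that case the operator can be chosen to be unitary.}
\smallskip

The first assertion is a general fact about coorbit spaces and holds for two different groups as well. The second is the main result. Counting states suggests only that $\chi$ should preserve volume, which for $d\geq2$ is much weaker than \eqref{cs}. In the other direction, the construction requires no smoothness, no generating function and no isotopy to the identity. Among the consequences are the following.

\begin{enumerate}
\item[$(i)$] Every bi-Lipschitz map of $\R^{2d}$ onto itself whose derivative is symplectic almost everywhere has a unitary quantization satisfying \eqref{fio}.
\item[$(ii)$] The outer $*$-automorphisms of the algebra of operators with symbols in $S^0_{0,0}$ correspond to the coarsely symplectic maps, taken up to bounded distance.
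\item[$(iii)$] The outer automorphism group of Sj\"ostrand's algebra is $\mathrm{Sp}(2d,\R)$.
\end{enumerate}

The idea of the proof is to attach a virtual vector bundle over phase space to every localized frame. All vector bundles over $\R^{2d}$ are trivial, but they need not be trivial in a uniformly continuous way. A Gabor frame yields a multiple of the line bundle $z\mapsto\CC\psi_z$, and \eqref{cs} says precisely that $\chi$ preserves the uniform class of this bundle. We show that the invariant is natural under quasi-isometries, and that it characterizes the Gabor frame up to unitary operators that are almost diagonal.

Several ingredients have predecessors. Theorem~\ref{thm-rigid} is modelled on the rigidity theory of Roe algebras \cite{SW,BV}, and quasi-isometries were used to compare wavelet coorbit spaces in \cite{FK}. Ludewig and Thiang \cite{LT} used the $K$-theory class of a Landau level in the Roe algebra as an obstruction to localized bases. That class is an integer and would detect only the orientation of $\chi$, so we work with the uniform Roe algebra. The deformation in Proposition~\ref{prop-index} follows the approach to the Thom isomorphism in \cite{ENN}, and the cancellation argument in Proposition~\ref{prop-A} follows Rieffel \cite{R2}.

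Section~\ref{sec-prel} fixes the notation and lists the results that we quote. The invariant is constructed in Section~\ref{sec-index}. Section~\ref{sec-kernel} contains the two kernel theorems, and Section~\ref{sec-ex} treats pseudodifferential operators, Sj\"ostrand's algebra and Besov spaces.

We determine the admissible quasi-isometries only for modulation spaces and for the affine group. We also leave open whether every coarsely symplectic map lies at bounded distance from a smooth canonical transformation.

\section{Preliminaries on Coorbit Spaces and $K$-Theory}\label{sec-prel}

We write $f\otimes h$ for the rank one operator $u\mapsto\langle u,h\rangle f$, and $A^{-*}=(A^{-1})^*$.

\subsection{Coorbit Spaces with Tempered Weights}
Let $G$ be a $\sigma$-compact locally compact group with left Haar measure. Let $\pi$ be an irreducible unitary representation of $G$ on $\cH$, possibly projective. We fix $\psi\in\cH$, put $\psi_x=\pi(x)\psi$, and assume that $Vf(x)=\langle f,\psi_x\rangle$ defines an isometry from $\cH$ into $L^2(G)$. We also fix a continuous submultiplicative weight $w\geq1$ with $w(e)=1$ and $w(x^{-1})=w(x)$, and we assume that
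\begin{equation}\label{standing}
\int_G w^{-N_0}<\infty\ \text{ for some }N_0,\qquad |V\psi|\leq C_Nw^{-N}\ \text{ for all }N.
\end{equation}
Put $\rho(x,y)=w(x^{-1}y)$. Then $\log\rho$ is a left invariant pseudometric, and $|\langle\psi_x,\psi_y\rangle|\leq C_N\rho(x,y)^{-N}$.

A weight $m>0$ is \emph{tempered} if $m(x)\leq Cm(y)\rho(x,y)^N$ for some $C$ and $N$. It is then equivalent to the continuous weight $\inf_ym(y)\rho(\cdot,y)^N$, by which we tacitly replace it. The coorbit space $\Co L^p_m(G)$, $1\leq p\leq\infty$, is defined by the norm
$$\|f\|_{p,m}=\|m\,Vf\|_{L^p(G)},$$
see \cite{FG,FR}. We use this norm only for $f\in\cH$ and allow the value $\infty$. By \eqref{standing}, the reproducing formula and H\"older's inequality,
\begin{equation}\label{atoms}
\|\psi_x\|_{p,m}\leq Cm(x),\qquad |Vf(y)|\,m(y)\leq C\|f\|_{p,m}.
\end{equation}

Given two sets of such data, the kernel of a bounded operator $A:\cH_1\to\cH_2$ is $k_A(x,y)=\langle A\psi_x,\psi_y\rangle$, $x\in G_1$, $y\in G_2$. As in \cite{BGS},
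\begin{equation}\label{factor}
V(Af)(y)=\int_{G_1}Vf(x)\,k_A(x,y)\,dx .
\end{equation}
We say that an invertible $A$ \emph{carries $\Co L^p_{m_1}(G_1)$ onto $\Co L^p_{m_2}(G_2)$} if $\|Af\|_{p,m_2}\asymp\|f\|_{p,m_1}$ for all $f\in\cH_1$.

A map $\chi:G_1\to G_2$ is a \emph{quasi-isometry} with \emph{quasi-inverse} $\chi':G_2\to G_1$ if
$$\rho_2(\chi x,\chi x')\leq C\rho_1(x,x')^N,\qquad \rho_1(\chi'y,\chi'y')\leq C\rho_2(y,y')^N$$
for some $C$ and $N$, and if $\rho_1(\chi'\chi x,x)$ and $\rho_2(\chi\chi'y,y)$ are bounded. We denote by $\cF(\chi)$ the space of bounded operators $A:\cH_1\to\cH_2$ with
$$|k_A(x,y)|\leq C_N\,\rho_2(\chi x,y)^{-N}\qquad\text{for all }N,$$
and we put $\Psi=\cF(\mathrm{id})$. Maps at bounded distance from each other define the same space.

\subsection{The Time-Frequency Plane}\label{sub-tf}
For $z=(q,\xi)\in\R^{2d}$ let $\pi(z)f(t)=e^{2\pi i\xi\cdot(t-q/2)}f(t-q)$, and let $[z,z']=q'\cdot\xi-q\cdot\xi'$. With $\psi(t)=2^{d/4}e^{-\pi|t|^2}$ one has
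\begin{equation}\label{gauss}
\langle\psi_z,\psi_{z'}\rangle=e^{\pi i[z,z']}\,e^{-\pi|z-z'|^2/2}.
\end{equation}
We take $w(z)=1+|z|$. The coorbit spaces are then the modulation spaces $M^p_m$ with polynomially moderate weights \cite{G01}, and $\cF(\chi)$ is defined by \eqref{fio}.

Subdividing segments into unit steps shows that the quasi-isometries in the above sense are those of the Euclidean metric. Each lies at bounded distance from a Lipschitz one, obtained by multilinear interpolation of its values on $\Z^{2d}$.

For $s>2d$ the operators with $|k_T(z,\zeta)|\leq C(1+|z-\zeta|)^{-s}$ form a Banach $*$-algebra that is inverse-closed in $B(L^2)$. The intersection $\Psi$ of these algebras consists of the operators with Weyl symbol in $S^0_{0,0}$; see \cite{GR} for both facts. By the holomorphic functional calculus, $T^{-1/2}\in\Psi$ whenever $T\in\Psi$ is positive and invertible on $L^2$.

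Finally, $W$ denotes the amalgam space with the norm $\|H\|_W=\sum_{k\in\Z^{2d}}\sup_{k+[0,1)^{2d}}|H|$.

\subsection{$K$-Theory}
We use the following facts. General references are \cite{Bl,Ka}.

\smallskip\noindent
(K1) \emph{Bott periodicity.} For even $n$, the group $K^0(\R^n)=K_0(C_0(\R^n))$ is infinite cyclic. It has a generator $\beta=[b]-[b_\infty]$, where $b$ is a smooth projection-valued matrix function that equals a constant $b_\infty$ outside a ball. For every $C^*$-algebra $D$, the product with $\beta$ is an isomorphism $K_0(D)\to K_0(D\otimes C_0(\R^n))$. If $Z$ is locally compact, then a class in $K^0(Z)$ has finite order if its Chern character in the \v Cech cohomology $H^*_c(Z;\mathbb{Q})$ vanishes.

\smallskip\noindent
(K2) \emph{The Pimsner--Voiculescu sequence} \cite{PV}. For an automorphism $\alpha$ of $D$ there is a natural exact sequence, with $j$ taken modulo $2$,
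$$K_j(D)\xrightarrow{1-\alpha_*}K_j(D)\to K_j(D\rtimes\Z)\to K_{j-1}(D)\xrightarrow{1-\alpha_*}K_{j-1}(D).$$
By the five lemma and induction, a $\Z^n$-equivariant homomorphism that induces isomorphisms in $K$-theory also does so for the crossed products by $\Z^n$.

\smallskip\noindent
(K3) \emph{Full corners.} Let $E\in D$ be a projection such that $DED$ spans a dense subspace. Then every projection in a matrix algebra over $D$ is equivalent to one over $EDE$, and the inclusion induces an isomorphism $K_0(EDE)\to K_0(D)$. No separability is required \cite{Exel}.

\smallskip\noindent
(K4) \emph{Cancellation.} The topological stable rank of unital $C^*$-algebras satisfies $\tsr(D\rtimes\Z)\leq\tsr(D)+1$. It equals $1$ if the invertible elements are dense, and it dominates the Bass stable rank \cite{R1}. If the latter is at most $s$, if $M\oplus D\cong M'\oplus D$ as $D$-modules, and if $M$ has a direct summand $D^s$, then $M\cong M'$ \cite{Wa}.

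\smallskip\noindent
(K5) \emph{Almost projections.} Let $a$ be a self-adjoint matrix over the unitization of $D$ with $\|a^2-a\|<1/4$, whose scalar part $a_\infty$ is a projection. Then
$$\langle a\rangle=[1_{(1/2,\infty)}(a)]-[a_\infty]\in K_0(D)$$
is unchanged under small perturbations of $a$. Let $\Phi_R:D'\to D$, $R\in\mathbb N$, be completely positive contractions with $\|\Phi_R(ff')-\Phi_R(f)\Phi_R(f')\|\to0$ for all $f,f'$. For $u=[e]-[e_\infty]\in K_0(D')$ the class $\Phi_{R*}u=\langle e_\infty+\Phi_R(e-e_\infty)\rangle$ is defined for large $R$. Every linear relation between finitely many classes is preserved for large $R$, because the partial isometry that implements it is mapped to an approximate partial isometry.

\section{Localized Frames and Their Index}\label{sec-index}

In this section $n=2d$ and $X=\R^n$. A family $(x_i)_{i\in I}$ in $X$ is \emph{relatively separated} if the number of its members in a unit cube is uniformly bounded. A matrix $(s_{ji})$ indexed by two such families $(x_i)$ and $(y_j)$ is a \emph{band matrix} if its entries are bounded and vanish once $|x_i-y_j|$ exceeds some constant. It is \emph{band-dominated} if it is a limit of band matrices in the operator norm on $\ell^2$.

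A \emph{localized frame} $\cE=(e_i,x_i)_{i\in I}$ consists of a Parseval frame $(e_i)$ of a Hilbert space $H_\cE$ and a relatively separated family $(x_i)$, such that the Gram matrix $C_\cE C_\cE^*$ is band-dominated. Here $C_\cE f=(\langle f,e_i\rangle)_i$. An operator $T:H_\cE\to H_{\cE'}$ is \emph{local} if $C_{\cE'}TC_\cE^*$ is band-dominated. We write $\cE\simeq\cE'$ if there is a local unitary operator.

Fix a Schwartz function $g$ and a lattice $\Lambda\subset X$ such that the vectors $g_\lambda=\pi(\lambda)g$ form a Parseval frame of $L^2(\R^d)$ \cite{G01}. For every quasi-isometry $\chi$ of $X$ we obtain localized frames
$$\cG=(g_\lambda,\lambda)_{\lambda\in\Lambda},\qquad\cG^\chi=(g_\lambda,\chi(\lambda))_{\lambda\in\Lambda}.$$
Our task will be to decide when $\cG^\chi\simeq\cG$.

By \eqref{gauss} we can choose $\nu>0$ so large that the Gram matrix of $(\psi_\gamma)_{\gamma\in\nu\Z^n}$ is invertible. Let $\Gamma=2\nu\Z^n$, and let $\cA=\ell^\infty(\Gamma)\rtimes\Gamma$ be the $C^*$-algebra of band-dominated matrices over $\Gamma$, the uniform Roe algebra. For a localized frame $\cE$ there is an injection $I\to\Gamma\times\{1,\dots,r\}$ that moves the points $x_i$ by a bounded distance. It turns the Gram matrix into a projection $P_\cE\in M_r(\cA)$. The correspondence $T\mapsto C_{\cE'}TC_\cE^*$ shows that $\cE\simeq\cE'$ if and only if $P_\cE$ and $P_{\cE'}$ are Murray--von Neumann equivalent. We put $[\cE]=[P_\cE]\in K_0(\cA)$. More on this group can be found in \cite{FA}; we need three properties.

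\begin{proposition}\label{prop-A}
$(i)$ The group $K_0(\cA)$ is torsion-free.

$(ii)$ If $[\cE]=[\cG]$, then $\cE\simeq\cG$.

$(iii)$ We have $[\cG]\neq0$, and $[\cE]\neq-[\cG]$ for every localized frame $\cE$.
\end{proposition}

\begin{proof}
$(i)$ For $\ell\geq2$ let $F_j(D)=K_j(D\otimes\mathcal O_{\ell+1})$ be $K$-theory with coefficients in $\Z/\ell$, where $\mathcal O_{\ell+1}$ is the Cuntz algebra. It satisfies (K2), and there is a natural exact sequence
$$0\to K_j(D)/\ell K_j(D)\to F_j(D)\to\{u\in K_{j-1}(D):\ell u=0\}\to0 .$$
Let $D_k=\ell^\infty(\Z^n)\rtimes\Z^k$, where $\Z^k$ shifts the first $k$ variables. We claim that $F_{k+1}(D_k)=0$, and that $F_k(D_k)$ is the group of all functions $\Z^{n-k}\to\Z/\ell$, with the remaining shifts acting as usual.

For $k=0$ this holds because $K_1(\ell^\infty)=0$ and $K_0(\ell^\infty)$ consists of the bounded integer-valued functions. On the group of all functions with values in $\Z/\ell$, the difference operator in one variable is surjective, and its kernel consists of the functions that do not depend on this variable. Hence (K2) gives the step from $k$ to $k+1$. Since $n$ is even and $D_n\cong\cA$, we obtain $F_1(\cA)=0$. Thus $K_0(\cA)$ has no $\ell$-torsion.

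$(ii)$ The synthesis operator $S:\ell^2(\nu\Z^n)\to L^2$ of $(\psi_\gamma)$ is local with respect to the standard basis and $\cG$, and $S^*S$ is invertible. So $S(S^*S)^{-1/2}$ is a local isometry. As $\Gamma$ has index $2^n$ in $\nu\Z^n$, the projective module $M$ defined by $P_\cG$ has a direct summand $\cA^{2^n}$. By (K4), $\tsr(\cA)\leq n+1\leq2^n$. If $M'$ is the module defined by $P_\cE$, then $M\oplus\cA^k\cong M'\oplus\cA^k$ for some $k$. Applying (K4) $k$ times gives $M\cong M'$, so the two projections are equivalent.

$(iii)$ An invariant mean on $\Gamma$, applied to the diagonal of a matrix, is a positive trace on $\cA$. It is strictly positive on $P_\cG$, whose diagonal is at least $\|g\|^2$ over a relatively dense subset of $\Gamma$.
\end{proof}

Let $\cB$ be the $C^*$-algebra of bounded uniformly continuous functions on $X$. For a Hilbert space $H$, consider the bounded, uniformly norm-continuous maps $T:X\to B(H)$ with $\sup_x\operatorname{rank}T(x)<\infty$. Their closure in the supremum norm is a $C^*$-algebra $\cU(H)$. Let $\cJ\subset\cU(\ell^2(\Gamma))$ be the closure of those $T$ for which there is an $r$ such that $T(x)_{\gamma\gamma'}=0$ unless $|\gamma-x|\leq r$ and $|\gamma'-x|\leq r$.

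\begin{lemma}\label{lem-U}
For a unit vector $e\in H$, the map $f\mapsto f\cdot e\otimes e$ induces an isomorphism $K_0(\cB)\to K_0(\cU(H))$. The inclusion $\cJ\subset\cU(\ell^2(\Gamma))$ also induces an isomorphism on $K_0$.
\end{lemma}

\begin{proof}
Let $T$ be bounded, uniformly continuous and of rank at most $r$. Let $(\phi_k)_{k\in\delta\Z^n}$ be the piecewise multilinear partition of unity. For small $\delta$ the map $\sum_k\phi_kT(k)$ is uniformly close to $T$. Write $T(k)=\sum_{j\leq r}\xi_{jk}\otimes\eta_{jk}$ with bounded vectors, using the singular value decomposition. For $k$ in a fixed coset $c$ of $2\delta\Z^n$ the sets $\{\phi_k\neq0\}$ are disjoint, whence
$$\sum_{k\in c}\phi_kT(k)=\sum_{j\leq r}\Big(\sum_{k\in c}\phi_k^{1/2}\xi_{jk}\Big)\otimes\Big(\sum_{k\in c}\phi_k^{1/2}\eta_{jk}\Big).$$
So $\cU(H)$ is the closed span of the maps $\xi\otimes\eta$ with bounded uniformly continuous $\xi,\eta:X\to H$. The same holds for $\cJ$, with $\xi(x)$ and $\eta(x)$ supported within bounded distance of $x$.

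If $\xi_0$ is such a map with $\|\xi_0(x)\|=1$, then $E=\xi_0\otimes\xi_0$ is a projection with corner $\cB E$. It is full, since $\xi\otimes\eta=(\xi\otimes\xi_0)E(\xi_0\otimes\eta)$. The first assertion follows from (K3) with $\xi_0=e$. For the second take $\xi_0=(\phi_\gamma^{1/2})_{\gamma\in\Gamma}$ with $\delta=2\nu$. Then $\cJ$ and $\cU(\ell^2(\Gamma))$ have the same full corner.
\end{proof}

From now on we identify $K_0(\cU(H))$ with $K_0(\cB)$. The identification does not depend on $e$. It is compatible with isometric embeddings of $H$, and with the pull-back $\chi^*T=T\circ\chi$ by a Lipschitz map. The \emph{coherent state bundle} is the projection
$$L\in\cU(L^2(\R^d)),\qquad L(z)=\psi_z\otimes\psi_z .$$

We define the index by means of frame multipliers with slowly varying symbols. Let $\cE$ be a localized frame, let $Y$ be a compact metric space, and let $\sigma_R:X\to Y$ be uniformly continuous for each $R\in\mathbb N$. Then
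\begin{equation}\label{Phi}
\Phi_R(F)(x)=\sum_{i\in I}F\Big(\sigma_R(x),\frac{x_i-x}{R}\Big)\,e_i\otimes e_i
\end{equation}
defines completely positive contractions $C_0(Y\times X)\to\cU(H_\cE)$.

These maps are asymptotically multiplicative. Indeed, write $\Phi_R(F)(x)=C_\cE^*\Delta_FC_\cE$ with a diagonal matrix $\Delta_F$, and let $P=C_\cE C_\cE^*$. Then
$$\Phi_R(F)(x)\Phi_R(F')(x)-\Phi_R(FF')(x)=C_\cE^*(\Delta_FP-P\Delta_F)\Delta_{F'}C_\cE .$$
Since $F$ is uniformly continuous, Schur's test shows that the commutator of $\Delta_F$ with a band matrix tends to $0$ as $R\to\infty$, uniformly in $x$. By approximation the same is true for $P$.

Taking for $Y$ a single point, we define the \emph{index}
$$\ind_R\cE=\Phi_{R*}\beta\in K_0(\cB)\qquad\text{for large }R.$$

\begin{proposition}\label{prop-index}
$(i)$ There are isomorphisms $\Theta_R:K_0(\cA)\to K_0(\cB)$ such that every localized frame satisfies $\ind_R\cE=\Theta_R[\cE]$ for large $R$. In particular, $K_0(\cB)$ is torsion-free.

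$(ii)$ For large $R$ we have $\ind_R\cG=k_R[L]$ with an integer $k_R\neq0$.

$(iii)$ If $\chi$ is a Lipschitz quasi-isometry of $X$, then $\chi^*\ind_R\cG^\chi=\deg\chi\cdot\ind_R\cG$ for large $R$.
\end{proposition}

\begin{proof}
$(i)$ For $t\geq0$ let $\gamma\in\Gamma$ act on $\ell^\infty(\Gamma)\otimes C_0(X)$ by translating the first factor by $\gamma$ and the second by $t\gamma$. Let $\cJ_t$ be the crossed product, so that $\cJ_0=\cA\otimes C_0(X)$. For $0\leq t\leq h$ these actions combine to an action on $\ell^\infty(\Gamma)\otimes C_0(X)\otimes C[0,h]$, with crossed product $\cJ_{[0,h]}$. Evaluation at $t$ is equivariant and is a homotopy equivalence of the coefficient algebras. By (K2), both maps
$$\cJ_0\longleftarrow\cJ_{[0,h]}\longrightarrow\cJ_h$$
induce isomorphisms in $K$-theory.

For $h>0$ we identify $\cJ_h$ with $\cJ$. Represent $\Gamma$ by the shifts of $\ell^2(\Gamma)$, and represent $F\in\ell^\infty(\Gamma)\otimes C_0(X)$ by $x\mapsto\diag\big(F(\gamma,h(\gamma-x))\big)_{\gamma\in\Gamma}$. This pair is covariant and defines a homomorphism $\cJ_h\to\cJ$. It is injective, because it is injective on the coefficient algebra and turns the faithful conditional expectation of the crossed product into the passage to the diagonal. It is also surjective. Namely, the maps that generate $\cJ$ have finitely many non-zero diagonals, and each of these comes from $\ell^\infty(\Gamma)\otimes C_0(X)$ by the Arzel\`a--Ascoli theorem.

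With $h=1/R$, let $\Theta_R$ be the composition
$$K_0(\cA)\to K_0(\cJ_0)\to K_0(\cJ_{[0,h]})\to K_0(\cJ_h)=K_0(\cJ)\to K_0(\cB).$$
It is an isomorphism by (K1) and Lemma~\ref{lem-U}.

To compute $\Theta_R[\cE]$ we may assume that $x_i\in\Gamma$, since moving the points by a bounded distance changes $\Phi_R(b-b_\infty)$ by $O(1/R)$. The algebra $\cA$ acts on $\cJ_{[0,h]}$ by multipliers. Write $P$ for $P_\cE\otimes1$ and $b$ for $1\otimes b$, and consider the matrix
$$a=b_\infty+P(b-b_\infty)P$$
over the unitization of $\cJ_{[0,h]}$. The function $b$ commutes with $\ell^\infty(\Gamma)$, and its commutator with a fixed shift has norm $O(h)$. Therefore $\|Pb-bP\|\to0$ and $\|a^2-a\|\to0$ as $h\to0$. At $t=0$ the matrix $a$ becomes the projection $Pb+(1-P)b_\infty$, and $\langle a\rangle$ becomes the product of $[\cE]$ and $\beta$. At $t=h$ it becomes $b_\infty+C_\cE\Phi_R(b-b_\infty)C_\cE^*$, and $\langle a\rangle$ becomes $\ind_R\cE$.

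$(ii)$ Let $f$ be an entry of $b-b_\infty$. The operator $\pi(x)\Phi_R(f)(0)\pi(x)^*$ is the multiplier with the symbol $f(\mu/R)$ for the Parseval frame $(\pi(x)g_\mu)_{\mu\in\Lambda}$. Its distance from $\Phi_R(f)(x)$ is therefore at most the norm of the matrix with the entries
$$\Big(f\Big(\frac{\mu}{R}\Big)-f\Big(\frac{\lambda-x}{R}\Big)\Big)\langle g_\lambda,\pi(x)g_\mu\rangle .$$
These entries are $O(R^{-1}(1+|\lambda-x-\mu|)^{-n-1})$. By Schur's test the distance is $O(1/R)$, uniformly in $x$.

Consequently $\ind_R\cG$ lies in the image of $K_0$ of the compact operators under the homomorphism $T\mapsto(\pi(x)T\pi(x)^*)_{x\in X}$. This group is generated by $[\psi\otimes\psi]$, which is mapped to $[L]$. Finally, $k_R\neq0$ by $(i)$ and Proposition~\ref{prop-A}$(iii)$.

$(iii)$ We use the rescaled maps
$$\sigma_R(x):X\to X,\qquad\sigma_R(x)(y)=\frac{\chi(x+Ry)-\chi(x)}{R}.$$
They fix $0$, have a common Lipschitz constant, and satisfy $|\sigma_R(x)(y)|\geq|y|/C-C$ with a common $C$. Their closure $Y$ in the topology of locally uniform convergence is thus compact and metrizable, and the evaluation $\mathrm{ev}:Y\times X\to X$ is continuous and proper. The degree of an element of $Y$ is determined by its restriction to one fixed large sphere. So the degree is locally constant on $Y$, and hence it is equal to $\deg\chi$ everywhere. Each map $\sigma_R:X\to Y$ is uniformly continuous because $\chi$ is Lipschitz.

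Let $\mathrm{pr}:Y\times X\to X$ be the projection, and put
$$u=\mathrm{ev}^*\beta-\deg\chi\cdot\mathrm{pr}^*\beta\in K^0(Y\times X).$$
The Chern character of $\beta$ lies in degree $n$, and so does that of $u$. The group $H^n_c(Y\times X;\mathbb Q)\cong H^0(Y;\mathbb Q)$ consists of locally constant functions, so its elements are determined by their restrictions to the fibres $\{\phi\}\times X$. For the Chern character of $u$ these restrictions vanish by the definition of the degree. By (K1), $u$ has finite order.

Now apply \eqref{Phi} to $\cG$ with this choice of $Y$ and $\sigma_R$. Since $K_0(\cB)$ is torsion-free, $\Phi_{R*}u=0$ for large $R$. Clearly $\Phi_{R*}\mathrm{pr}^*\beta=\ind_R\cG$. On the other hand,
$$\Phi_R(f\circ\mathrm{ev})(x)=\sum_{\lambda\in\Lambda}f\Big(\frac{\chi(\lambda)-\chi(x)}{R}\Big)g_\lambda\otimes g_\lambda ,$$
and this shows that $\Phi_{R*}\mathrm{ev}^*\beta=\chi^*\ind_R\cG^\chi$.
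\end{proof}

\section{Kernel Theorems for Isomorphisms}\label{sec-kernel}

We return to general groups, always under the assumption \eqref{standing}. The first step is a kernel theorem for the operators that are bounded on all weighted coorbit spaces at once.

\begin{lemma}\label{lem-F}
Let $1\leq p\leq\infty$.

$(i)$ For quasi-isometries we have $\cF(\chi)^*=\cF(\chi')$ and $\cF(\chi_2)\cF(\chi_1)\subset\cF(\chi_2\circ\chi_1)$. If $A\in\cF(\chi)$ and $m$ is tempered, then $\|Af\|_{p,m}\leq C\|f\|_{p,m\circ\chi}$.

$(ii)$ An operator $T\in B(\cH)$ belongs to $\Psi$ if and only if $\|Tf\|_{p,m}\leq C_m\|f\|_{p,m}$ for every tempered weight $m$.
\end{lemma}

\begin{proof}
$(i)$ Each of $\rho_2(\chi x,y)$ and $\rho_1(x,\chi'y)$ is bounded by a constant times a power of the other. This gives the statement about adjoints. The statement about products follows from $k_{BA}(x,z)=\int k_A(x,y)k_B(y,z)\,dy$ and from $\rho_3(\chi_2\chi_1x,z)\leq C\rho_2(\chi_1x,y)^N\rho_3(\chi_2y,z)$. Finally, $|k_A(x,y)|m(y)/m(\chi x)$ decays faster than every power of $\rho_2(\chi x,y)$ and of $\rho_1(x,\chi'y)$. So its integrals in either variable are bounded, and Schur's test applies to \eqref{factor}.

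$(ii)$ One direction is contained in $(i)$. For the other, \eqref{atoms} yields
\begin{equation}\label{allm}
|k_T(x,y)|\leq C_m\,m(x)/m(y)\qquad\text{for every tempered }m.
\end{equation}
Suppose that $|k_T(x_j,y_j)|\rho(x_j,y_j)^N\to\infty$ for some $N$. Write $\delta=\log\rho$. As $k_T$ is bounded, $r_j=\delta(x_j,y_j)\to\infty$. One of the two points, say $a_j$, satisfies $\delta(e,a_j)\geq r_j/2$; call the other one $b_j$. After passing to a subsequence, either always $a_j=x_j$ or always $a_j=y_j$, and $r_{j+1}\geq\max(2r_j,4\delta(e,b_j))$. The function
$$\phi(x)=\sup_j\big(r_j/4-\delta(x,a_j)\big)_+$$
is finite and $1$-Lipschitz with respect to $\delta$. At $b_j$ the terms with index at least $j$ vanish, so $\phi(b_j)\leq r_j/8$, whereas $\phi(a_j)\geq r_j/4$. Hence one of the tempered weights $m=e^{\pm8N\phi}$ satisfies $m(x_j)/m(y_j)\leq\rho(x_j,y_j)^{-N}$ for all $j$. This contradicts \eqref{allm}.
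\end{proof}

\begin{theorem}\label{thm-rigid}
Let $A:\cH_1\to\cH_2$ be bounded and invertible, and let $1\leq p\leq\infty$. The following are equivalent.

$(i)$ $A$ carries each space $\Co L^p_{m_1}(G_1)$ with a tempered weight onto some space $\Co L^p_{m_2}(G_2)$ with a tempered weight, and all of the latter occur.

$(ii)$ $A\Psi_1A^{-1}=\Psi_2$.

$(iii)$ There is a quasi-isometry $\chi:G_1\to G_2$ with $A\in\cF(\chi)$ and $A^{-1}\in\cF(\chi')$.

\noindent The map $\chi$ is unique up to bounded distance, and one may take $m_1=m_2\circ\chi$.
\end{theorem}

\begin{proof}
The implications $(iii)\Rightarrow(i)\Rightarrow(ii)$ follow from Lemma~\ref{lem-F}. Assume $(ii)$.

With the norms $\|T\|_N=\sup|k_T|\rho^N$, each $\Psi_j$ is a Fr\'echet space that embeds continuously into $B(\cH_j)$. By the closed graph theorem, $T\mapsto ATA^{-1}$ is continuous from $\Psi_1$ to $\Psi_2$. We apply this to $T=\psi_x\otimes\psi_{x'}$, which satisfies $\|T\|_N\leq C_N\rho_1(x,x')^N$. Put $F_x=V(A\psi_x)$ and $\tilde F_x=V(A^{-*}\psi_x)$. Then for every $N$ there is an $N'$ with
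\begin{equation}\label{prod}
|F_x(y)|\,|\tilde F_{x'}(y')|\leq C_N\,\rho_1(x,x')^{N'}\rho_2(y,y')^{-N}.
\end{equation}

The $L^2$-norms of $F_x$ and $\tilde F_x$ are bounded above and below. We split the integral of $|F_x(y)\tilde F_x(y')|^2$ at $\rho_2(y,y')=r$, and use \eqref{prod} and Schur's test on the far part. This gives
$$\|F_x\|_2^2\|\tilde F_x\|_2^2\leq|\{w_2\leq r\}|\,\|F_x\|_\infty^2\|\tilde F_x\|_2^2+C\|F_x\|_2\|\tilde F_x\|_2\int_{\{w_2>r\}}w_2^{-N_0}.$$
Choosing $r$ large, we see that $\|F_x\|_\infty$ is bounded below. The same holds for $\|\tilde F_x\|_\infty$. So there are $c>0$ and points $\chi x,\tilde\chi x\in G_2$ with
\begin{equation}\label{peak}
|F_x(\chi x)|\geq c,\qquad|\tilde F_x(\tilde\chi x)|\geq c .
\end{equation}
We insert these points into \eqref{prod}. First we find that $\rho_2(\chi x,\tilde\chi x)$ is bounded, and then that
$$|k_A(x,y)|+|k_{A^{-*}}(x,y)|\leq C_N\rho_2(\chi x,y)^{-N},\qquad\rho_2(\chi x,\chi x')\leq C\rho_1(x,x')^{N'}.$$

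The same argument for $A^{-1}$ produces a map $\chi':G_2\to G_1$ with the corresponding estimates for $k_{A^{-1}}$ and $k_{A^*}$. Since $|k_{A^*}(\chi x,x)|\geq c$ by \eqref{peak}, the function $\rho_1(\chi'\chi x,x)$ is bounded. By symmetry, so is $\rho_2(\chi\chi'y,y)$. This proves $(iii)$. If also $A\in\cF(\chi_1)$, then \eqref{peak} shows that $\rho_2(\chi_1x,\chi x)$ is bounded.
\end{proof}

\subsection{Quantization}
We now work in the setting of Section~\ref{sub-tf} and determine which maps occur in Theorem~\ref{thm-rigid}.

\begin{theorem}\label{thm-main}
For a quasi-isometry $\chi$ of $\R^{2d}$ the following are equivalent.

$(i)$ $\chi$ is coarsely symplectic.

$(ii)$ $\cF(\chi)$ contains a unitary operator.

$(iii)$ There is an invertible operator $A$ on $L^2(\R^d)$ with $|k_A(z,\zeta)|\leq H(\zeta-\chi(z))$ for some $H\in W$.

$(iv)$ The closure of $\cF(\chi)$ in the operator norm contains an invertible operator.
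\end{theorem}

The following lemma connects \eqref{cs} with the index.

\begin{lemma}\label{lem-L}
A Lipschitz quasi-isometry $\chi$ is coarsely symplectic if and only if $\chi^*[L]=[L]$ in $K_0(\cB)$.
\end{lemma}

\begin{proof}
Put $c(z,z')=[\chi z,\chi z']-[z,z']$. For a chain $\gamma=(z_0,\dots,z_\ell)$ let $c(\gamma)=\sum c(z_{j-1},z_j)$ and $|\gamma|=\sum|z_j-z_{j-1}|$. All chains below have steps of length at most $1$. If $\gamma$ is closed, then $\sum[z_{j-1},z_j]=\sum[z_{j-1}-z_0,z_j-z_{j-1}]$, and likewise for its image. Hence
\begin{equation}\label{quad}
|c(\gamma)|\leq C|\gamma|^2\qquad\text{for closed }\gamma .
\end{equation}
For a real function $\theta$ we put $h(z,z')=\theta(z)-\theta(z')+\pi c(z,z')$. By \eqref{gauss}, the rank one operators $v(z)=e^{i\theta(z)}\psi_{\chi z}\otimes\psi_z$ have the Hilbert--Schmidt inner products
\begin{equation}\label{hs}
\langle v(z),v(z')\rangle=e^{ih(z,z')}\,e^{-\pi(|\chi z-\chi z'|^2+|z-z'|^2)/2}.
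\end{equation}

\emph{Suppose that \eqref{cs} holds.} We first show that $\pi|c(\gamma)|\leq C_1|\gamma|$ for all closed chains. For $|\gamma|\leq1$ this follows from \eqref{quad}. Otherwise we group consecutive steps into at most $2|\gamma|+1$ blocks of length at most $1$. Replacing a block by its chord changes $c(\gamma)$ by a bounded amount, again by \eqref{quad}, and \eqref{cs} applies to the chain of chords.

It follows that
$$\theta(z)=\inf\{\pi c(\gamma)+C_1|\gamma|:\ \gamma\text{ is a chain from }0\text{ to }z\}$$
is finite. For $|z-z'|\leq1$ we have $\theta(z')\leq\theta(z)+\pi c(z,z')+C_1|z-z'|$. As $c$ is antisymmetric, $|h(z,z')|\leq C_1|z-z'|$. By \eqref{hs}, $v$ is uniformly continuous. It satisfies $v^*v=L$ and $vv^*=\chi^*L$, so $[L]=\chi^*[L]$.

\emph{Suppose that $\chi^*[L]=[L]$.} By (K3) there are an $r$ and a uniformly continuous family of partial isometries on $L^2\oplus\CC^r$ with initial spaces $\CC\psi_z\oplus\CC^r$ and final spaces $\CC\psi_{\chi z}\oplus\CC^r$. Its exterior power of order $r+1$ is also uniformly continuous. It has the form $e^{i\theta(z)}\xi_{\chi z}\otimes\xi_z$, where $\xi_z=\psi_z\wedge e_1\wedge\dots\wedge e_r$. Since $X$ is simply connected, we can choose $\theta$ real and continuous.

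We have $\langle\xi_z,\xi_{z'}\rangle=\langle\psi_z,\psi_{z'}\rangle$, so \eqref{hs} holds for this family. Hence there is a $\delta\in(0,1)$ such that $h$ stays within distance $1$ of $2\pi\Z$ on the set $\{|z-z'|\leq\delta\}$. This set is connected, and $h$ is continuous and vanishes on the diagonal. Thus $|h|\leq1$ on this set. Summing over a closed chain $\gamma$ with $\ell$ steps of length at most $\delta$, we obtain $\pi|c(\gamma)|\leq\ell$. In a general closed chain we divide each step into $\lceil1/\delta\rceil$ equal parts. By \eqref{quad} this changes $c(\gamma)$ by a bounded amount per step, and \eqref{cs} follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-main}]
All four conditions are unaffected by a bounded perturbation of $\chi$. For $(i)$, note that adding bounded vectors $u_j$ to the points $\zeta_j=\chi(z_j)$ changes the first sum in \eqref{cs} by
$$\sum_j[u_j,\zeta_{j+1}-\zeta_{j-1}]+\sum_j[u_{j-1},u_j]=O(\ell).$$
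So we may assume that $\chi$ and $\chi'$ are Lipschitz. The linear homotopy from $\chi\circ\chi'$ to the identity is Lipschitz and moves points by a bounded distance. Consequently $\deg\chi=\pm1$, and $\chi^*$ is injective on $K_0(\cB)$.

$(ii)\Rightarrow(iii)$ is obvious.

$(iii)\Rightarrow(iv)$ By \eqref{factor}, $A=V^*\mathfrak AV$, where $\mathfrak A$ is the integral operator with the kernel $k_A$. Let $\mathfrak A_r$ be obtained by restricting this kernel to $|\zeta-\chi(z)|\leq r$. Then $V^*\mathfrak A_rV\in\cF(\chi)$. The preimages of unit cubes under $\chi$ have bounded measure, so Schur's test gives $\|\mathfrak A-\mathfrak A_r\|\leq C\|H1_{\{|\cdot|>r\}}\|_W\to0$.

$(iv)\Rightarrow(ii)$ The invertible operators form an open set, so $\cF(\chi)$ contains an invertible $A$. Then $A^*A\in\Psi$, and the unitary operator $A(A^*A)^{-1/2}$ belongs to $\cF(\chi)$.

$(ii)\Rightarrow(i)$ A unitary $U\in\cF(\chi)$ satisfies $|\langle Ug_\lambda,g_\mu\rangle|\leq C_N(1+|\mu-\chi(\lambda)|)^{-N}$ by \eqref{factor}. Hence $\cG^\chi\simeq\cG$. For large $R$, Proposition~\ref{prop-index} gives
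$$k_R\,\chi^*[L]=\chi^*\ind_R\cG=\chi^*\ind_R\cG^\chi=k_R\deg\chi\cdot[L].$$
Since $K_0(\cB)$ is torsion-free, we may cancel $k_R$. Comparing ranks at one point shows that $\deg\chi=1$. Now apply Lemma~\ref{lem-L}.

$(i)\Rightarrow(iv)$ By Lemma~\ref{lem-L} and Proposition~\ref{prop-index}, for large $R$,
$$\chi^*\ind_R\cG^\chi=\deg\chi\cdot k_R[L]=\deg\chi\cdot\chi^*\ind_R\cG .$$
As $\chi^*$ and $\Theta_R$ are injective, $[\cG^\chi]=\pm[\cG]$. Proposition~\ref{prop-A} excludes the minus sign and provides a unitary $U$ that is local from $\cG^\chi$ to $\cG$. Thus $U$ is a norm limit of operators $C_\cG^*SC_\cG$, where $S=(s_{\mu\lambda})$ has bounded entries that vanish for large $|\mu-\chi(\lambda)|$. The kernel of such an operator is $\sum s_{\mu\lambda}\langle\psi_z,g_\lambda\rangle\langle g_\mu,\psi_\zeta\rangle$, so the operator lies in $\cF(\chi)$.
\end{proof}

\section{Examples and Applications}\label{sec-ex}

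\subsection{Modulation Spaces and Pseudodifferential Operators}
If $A\in\cF(\chi)$ is invertible on $L^2(\R^d)$, then $A^{-1}=(A^*A)^{-1}A^*\in\cF(\chi')$. By Theorem~\ref{thm-rigid}, the symmetries of the modulation spaces are therefore exactly the invertible elements of the spaces $\cF(\chi)$. In particular, the group $\mathrm{Sym}$ of symmetries does not depend on $p$. Let $\mathrm{CSp}$ be the set of coarsely symplectic quasi-isometries, up to bounded distance.

\begin{corollary}
$\mathrm{CSp}$ is a group under composition, and there is an exact sequence
$$1\to\Psi^\times\to\mathrm{Sym}\to\mathrm{CSp}\to1 .$$
Every $*$-automorphism of $\Psi$ is conjugation by a unitary symmetry. The $*$-automorphisms modulo conjugation by unitary elements of $\Psi$ form a group isomorphic to $\mathrm{CSp}$.
\end{corollary}

\begin{proof}
By Theorem~\ref{thm-rigid} and Lemma~\ref{lem-F}, $A\mapsto\chi$ is a homomorphism whose kernel is the group $\Psi^\times$ of invertible elements of $\Psi$. By Theorem~\ref{thm-main} its image is $\mathrm{CSp}$, even if we restrict it to unitary symmetries.

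The algebra $\Psi$ contains all operators $\psi_z\otimes\psi_{z'}$. So a non-zero idempotent $E\in\Psi$ has rank one if and only if $E\Psi E=\CC E$. A $*$-automorphism $\theta$ therefore maps $E=\psi\otimes\psi$ to $\phi\otimes\phi$ for a unit vector $\phi$. Applying $\theta$ to $ET^*TE=\|T\psi\|^2E$ gives $\|\theta(T)\phi\|=\|T\psi\|$. Thus $T\psi\mapsto\theta(T)\phi$ extends to a unitary operator that implements $\theta$. This operator is unique up to a scalar, and it is a symmetry by Theorem~\ref{thm-rigid}.
\end{proof}

\begin{corollary}\label{cor-lip}
$(i)$ Let $\chi$ be a bi-Lipschitz map of $\R^{2d}$ onto itself whose derivative is symplectic almost everywhere. Then $\cF(\chi)$ contains a unitary operator. It carries $M^p_{m\circ\chi}$ onto $M^p_m$ for all $p$ and all polynomially moderate $m$.

$(ii)$ An invertible linear map satisfies the conditions of Theorem~\ref{thm-main} if and only if it is symplectic.
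\end{corollary}

\begin{proof}
$(i)$ The locally bounded $1$-form $[\chi,d\chi]-[z,dz]$ is closed in the sense of distributions, as one sees by mollifying $\chi$. So it is the differential of a locally Lipschitz function $\theta$. Integration along segments gives
$$\big|\theta(z')-\theta(z)-[\chi z,\chi z']+[z,z']\big|\leq C|z-z'|^2$$
for almost all pairs $(z,z')$, and then for all pairs by continuity. Summing over a closed chain, we obtain \eqref{cs}.

$(ii)$ For a linear map $S$, apply \eqref{cs} to the boundary of the triangle with the vertices $0,Rz,Rz'$, divided into $O(R)$ steps. This gives $R^2|[Sz,Sz']-[z,z']|=O(R)$. The converse is clear.
\end{proof}

For instance, the map $(q_1,q_2,\xi_1,\xi_2)\mapsto(2q_1,q_2/2,\xi_1,\xi_2)$ preserves volume and orientation, but no invertible operator has its kernel concentrated along the graph of this map.

\subsection{Sj\"ostrand's Algebra}
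For a bounded operator $T$ on $L^2(\R^d)$ let $H_T(u)=\sup_z|k_T(z,z+u)|$. Let $\cC$ be the Banach $*$-algebra of all $T$ with $\|H_T\|_W<\infty$. By \cite{G06} this is Sj\"ostrand's algebra \cite{Sj} of the operators with Weyl symbol in $M^{\infty,1}(\R^{2d})$. A non-zero operator $f\otimes h$ belongs to $\cC$ if and only if $f,h\in M^1$.

For $S\in\mathrm{Sp}(2d,\R)$ let $U_S$ be a metaplectic operator, that is, a unitary operator with $U_S\pi(z)U_S^*=\pi(Sz)$. It lies in $\cF(S)$ and normalizes $\cC$. The products $U_SB$ with $B\in\cC$ are the generalized metaplectic operators of \cite{CGNR2}. In the spirit of the Beurling--Helson theorem, nonlinear maps do not occur for this algebra.

\begin{theorem}
Every algebra automorphism of $\cC$ has the form $T\mapsto ATA^{-1}$ with $A=U_SB$, where $B$ is invertible in $\cC$ and $S\in\mathrm{Sp}(2d,\R)$ is unique. Thus the outer automorphism group of $\cC$ is $\mathrm{Sp}(2d,\R)$.
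\end{theorem}

\begin{proof}
Let $\theta$ be an automorphism.

\emph{Spatial implementation.} As above, $\theta$ maps $E=\psi\otimes\psi$ to a rank one idempotent $\phi\otimes\phi'$. It maps $\cC E$ onto $\cC\theta(E)$, and $E\cC$ onto $\theta(E)\cC$. Hence there are linear bijections $A$ and $A'$ of $M^1$ with
$$\theta(f\otimes\psi)=Af\otimes\phi',\qquad\theta(\psi\otimes h)=\phi\otimes A'h .$$
Multiplying these operators in both orders gives $\theta(f\otimes h)=Af\otimes A'h$ and $\langle Af,A'h\rangle=\langle f,h\rangle$. By the closed graph theorem, $A$, $A'$ and their inverses are bounded on $M^1$. The kernel $\langle A\psi_z,\psi_\zeta\rangle=\langle\psi_z,A'^{-1}\psi_\zeta\rangle$ therefore satisfies both conditions of Schur's test, as in \cite{BGS}. The same is true for $A^{-1}$. So $A$ extends to an invertible operator on $L^2$, with $A'=A^{-*}$. Applying $\theta$ to $T(f\otimes\psi)=Tf\otimes\psi$ shows that $\theta(T)=ATA^{-1}$. By the closed graph theorem, $\theta$ is bounded on $\cC$.

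\emph{A common envelope.} For a finite set $\Lambda_0\subset\Lambda$ and independent random signs $\epsilon_\lambda$, the operators $T_\epsilon=\sum_{\lambda\in\Lambda_0}\epsilon_\lambda\,g_\lambda\otimes g_\lambda$ are bounded in $\cC$, uniformly in $\Lambda_0$ and $\epsilon$. Since $\theta(g_\lambda\otimes g_\lambda)=\mathbb E(\epsilon_\lambda\theta(T_\epsilon))$, we have
$$H_{\theta(g_\lambda\otimes g_\lambda)}\leq\mathbb E\,H_{\theta(T_\epsilon)}\qquad\text{for all }\lambda\in\Lambda_0.$$
By monotone convergence, $H=\sup_{\lambda\in\Lambda}H_{\theta(g_\lambda\otimes g_\lambda)}$ lies in $W$. For $F_\lambda=V(Ag_\lambda)$ and $\tilde F_\lambda=V(A^{-*}g_\lambda)$ this means that
$$|F_\lambda(\zeta)|\,|\tilde F_\lambda(\zeta')|\leq H(\zeta-\zeta').$$
These functions are bounded above in $L^1$ and below in $L^2$, so their suprema are bounded below. We insert points at which they are large, as in the proof of Theorem~\ref{thm-rigid}. This gives $c>0$, a map $\chi:\Lambda\to\R^{2d}$ and $H_1\in W$ such that
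\begin{equation}\label{env}
|F_\lambda(\chi\lambda)|\geq c,\qquad|F_\lambda(\zeta)|+|\tilde F_\lambda(\zeta)|\leq H_1(\zeta-\chi\lambda).
\end{equation}

\emph{Linearity.} The operators $\pi(\mu)$, $\mu\in\Lambda$, are bounded in $\cC$, and hence so are $T_\mu=\theta(\pi(\mu))$. By \eqref{env} and \eqref{factor},
$$\|g\|^2=|\langle T_\mu Ag_\lambda,A^{-*}g_{\lambda+\mu}\rangle|\leq\iint H_1(s)H_1(t)\,H_{T_\mu}\big(\chi(\lambda+\mu)-\chi(\lambda)+t-s\big)\,ds\,dt .$$
As a function of $\chi(\lambda+\mu)-\chi(\lambda)$, the right-hand side is bounded in $W$, uniformly in $\mu$. Therefore the set
$$D_\mu=\{\chi(\lambda+\mu)-\chi(\lambda):\lambda\in\Lambda\}$$
meets at most $C$ of the cubes $k+[0,1)^{2d}$, with $C$ independent of $\mu$.

Letting $\mu$ run through a basis of $\Lambda$, we see that $\chi$ is Lipschitz on $\Lambda$. Any two points of $D_\mu$ are then joined by a chain in $D_\mu$ whose steps are bounded independently of $\mu$. Hence the sets $D_\mu$ have uniformly bounded diameter. In particular, $\chi(\lambda+\mu)-\chi(\lambda)-\chi(\mu)$ is bounded. By the usual argument of Hyers, $S\lambda=\lim_k2^{-k}\chi(2^k\lambda)$ is additive and $\chi-S$ is bounded. We extend $S$ linearly to $\R^{2d}$.

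If $S$ were singular, infinitely many points $\chi\lambda$ would lie in a bounded set. This contradicts \eqref{env}, because $Ag_\lambda\to0$ weakly and therefore $F_\lambda\to0$ locally uniformly as $\lambda\to\infty$. So $S$ is invertible.

\emph{Conclusion.} From $k_A(z,\zeta)=\sum_\lambda\langle\psi_z,g_\lambda\rangle F_\lambda(\zeta)$ and \eqref{env} we obtain $|k_A(z,\zeta)|\leq H_2(\zeta-Sz)$ with $H_2\in W$, and the same estimate holds for $A^{-*}$. By Corollary~\ref{cor-lip}$(ii)$, $S$ is symplectic. It follows that $B=U_S^*A$ and $B^{-*}=U_S^*A^{-*}$ lie in $\cC$.

For the uniqueness of $S$, note that $\theta$ determines $A$ up to a scalar. Moreover $U_S\in\cC$ only for $S=I$, since $|k_{U_S}(z,Sz+u)|$ does not depend on $z$.
\end{proof}

\subsection{Besov Spaces}
Let $G_{\mathrm{aff}}=\R\rtimes\R^*$ act on $L^2(\R)$ by translations and dilations. Let $\psi$ be a Meyer wavelet \cite{Meyer}, with the Haar measure normalized so that $V$ is an isometry. Let $\log w(b,a)$ be the hyperbolic distance from $i$ to $b+i|a|$. Then \eqref{standing} holds, because $V\psi$ decays rapidly in $b$ and vanishes unless $|a|$ lies in a compact subset of $(0,\infty)$. The weights $|a|^{-s}$ are tempered and yield the homogeneous Besov spaces. The quasi-isometries of $G_{\mathrm{aff}}$ are those of the hyperbolic plane. In contrast to Theorem~\ref{thm-main}, there is no obstruction here.

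\begin{proposition}
For every quasi-isometry $\chi$ of $G_{\mathrm{aff}}$, the space $\cF(\chi)$ contains a unitary operator.
\end{proposition}

\begin{proof}
The set $\Lambda=\{(2^jk,2^j):j,k\in\Z\}$ indexes an orthonormal basis $(\psi_\lambda)$. It is a separated net in the hyperbolic plane and hence a non-amenable metric space. By Whyte's theorem \cite{Whyte}, a quasi-isometry between non-amenable, uniformly discrete spaces of bounded geometry lies at bounded distance from a bijection. So there is a permutation $\sigma$ of $\Lambda$ at bounded distance from $\chi$. The unitary operator $\psi_\lambda\mapsto\psi_{\sigma(\lambda)}$ has the kernel $\sum_\lambda\langle\psi_x,\psi_\lambda\rangle\langle\psi_{\sigma(\lambda)},\psi_y\rangle$, and so it belongs to $\cF(\chi)$.
\end{proof}

\subsection{Two Different Groups}
A unitary operator that maps a Wilson basis \cite{G01} onto the Meyer basis identifies the unweighted spaces $M^p(\R)$ and $\Co L^p(G_{\mathrm{aff}})$ for all $p$ simultaneously. No operator does the same for the two families of weighted spaces. By Theorem~\ref{thm-rigid}, such an operator would yield a quasi-isometry between the Euclidean plane and the hyperbolic plane, and these have different volume growth.

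\end{document}
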